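\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PC}{\mathbb{P}\mathcal{C}}
\newcommand{\oX}{\overline{X}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}
\newtheorem*{MainThm}{Theorem \ref{thm:Main}}
\newtheorem*{CylThm}{Theorem \ref{thm:Cylinders}}
\numberwithin{equation}{section}

\title{An approximation of hyperbolic groups by products of quasi-trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study actions of a hyperbolic group $\Gamma$ on finite products of quasi-trees. Bestvina, Bromberg and Fujiwara showed that if $\Gamma$ is residually finite, then some such action has quasi-isometrically embedded orbits. We remove the hypothesis of residual finiteness, and we show that the multiplicative constant can be taken arbitrarily close to 1. In fact, products of quasi-trees are dense in the space of metric structures on $\Gamma$, for the extension of the symmetrized Thurston metric. Lastly, we show that every hyperbolic group has globally stable cylinders, which answers a question of Rips and Sela.
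\end{abstract}

\maketitle

\section{Introduction}
Buyalo, Dranishnikov and Schroeder showed in \cite{BDS07} that every hyperbolic group $\Gamma$ embeds quasi-isometrically in a finite product of trees. In general, this cannot be done equivariantly, since a group with property (T) fixes a point in every tree on which it acts. A \textbf{quasi-tree} is a connected graph that is quasi-isometric to a tree, and actions on quasi-trees are far more plentiful. Following Bestvina, Bromberg and Fujiwara \cite{BBF21}, a finitely generated group has \textbf{property (QT)} if it acts isometrically on a finite product of quasi-trees, with the $\ell^1$ metric, so that orbit maps are quasi-isometric embeddings.

It is shown in \cite{BBF21} that \emph{residually finite} hyperbolic groups have property (QT), and Petyt, Spriano and Zalloum gave another proof under the same hypothesis \cite{PSZ25}. This left open the case of a general hyperbolic group. A recent preprint \cite{OAI26} announces a torsion-free hyperbolic group that is not residually finite, so the general case should not be expected to reduce to the known one.

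We settle the general case, and we control the distortion of the embedding. Let $\D(\Gamma)$ be the set of left-invariant, Gromov hyperbolic pseudometrics on $\Gamma$ that are quasi-isometric to a word metric. It contains the word metrics, and the orbit metrics of all geometric actions of $\Gamma$ on geodesic spaces.

\begin{theorem}
\label{thm:Main}
Let $\Gamma$ be a non-elementary hyperbolic group, let $d \in \D(\Gamma)$, and let $\epsilon > 0$. Then there are quasi-trees $T_1, \dots, T_k$ with isometric actions of $\Gamma$, vertices $p_i \in T_i$, and a constant $C$ so that
\[
 (1-\epsilon)\, d(1,g) - C \leq \sum_{i=1}^k d_{T_i}(p_i, g p_i) \leq (1+\epsilon)\, d(1,g) + C
\]
for all $g \in \Gamma$.
\end{theorem}

Here all edges of $T_i$ have the same length, which depends on $i$. An elementary hyperbolic group acts properly and cocompactly on a point or a line, so we get:

\begin{cor}
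\label{cor:QT}
Every hyperbolic group has property (QT).
\end{cor}

As far as we know, the constants $1 \pm \epsilon$ are new even for residually finite groups. On the other hand, our proof gives no bound on the number of factors, whereas $\dim \partial \Gamma + 1$ trees suffice in \cite{BDS07}.

\begin{ques}
Does every hyperbolic group admit an equivariant quasi-isometric embedding into a product of $\dim \partial \Gamma + 1$ quasi-trees?
\end{ques}

\subsection{Connection to the Thurston metric}
Our way of measuring distortion comes from Sapir's extension of the symmetrized Thurston metric to the projective filling currents of a closed surface \cite{Sapir22}. She compares two currents by the ratio of their length functions, evaluated on \emph{all} geodesic currents. This ratio is a continuous function on the compact space of projective currents, so it is bounded above and below as soon as neither length function has a zero. The same formula makes sense for any hyperbolic group. Each $d \in \D(\Gamma)$ has a length function $\ell_d$ on currents, and
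\[
 d_{Th}(d,d') = \sup_{\nu \neq 0} \log \frac{\ell_{d'}(\nu)}{\ell_d(\nu)} + \sup_{\nu \neq 0} \log \frac{\ell_d(\nu)}{\ell_{d'}(\nu)}
\]
is the distance that Oreg\'on-Reyes studies on $\D(\Gamma)$ modulo rough similarity \cite{OR23}. In this language, Theorem \ref{thm:Main} gives the following.

\begin{cor}
\label{cor:Dense}
The pseudometrics in $\D(\Gamma)$ that come from actions on finite products of quasi-trees are dense with respect to $d_{Th}$.
\end{cor}

Word metrics are known to be dense \cite{OR23}, and Brody and Reyes approximate certain real hyperbolic lattices by cubulations \cite{BR24}. Corollary \ref{cor:Dense} also applies to groups with property (T), which have no cubulations.

Our construction avoids residual finiteness. In \cite{BBF21}, that hypothesis provides finite index subgroups under which the translates of an axis have small overlaps, with uniform constants. We make no attempt at uniformity. Given a single bi-infinite geodesic and a large integer $K$, we build a quasi-tree whose metric counts how often a segment follows a translate of that geodesic for time about $2K$. How large $K$ must be depends on the geodesic in an uncontrolled way. However, these quasi-trees can tell any two mutually singular currents apart (Lemma \ref{lem:Singular}). Since the space of projective currents is compact, it follows that finitely many of them bring the ratio of lengths uniformly close to 1.

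Several ingredients are adapted from elsewhere. The counting functions are in the spirit of the counting quasimorphisms of Epstein and Fujiwara \cite{EF97}. To make the counts stable, we enlarge a shadow until it swallows all smaller shadows that touch it. This device is familiar from the coverings in \cite{BDS07} and from nice sets in one-dimensional dynamics \cite{RL07}.

\subsection{Stable cylinders}
The same counting functions answer a second question. In their work on equations in hyperbolic groups, Rips and Sela \cite{RS95} thickened geodesics to \emph{cylinders}, so that the cylinders on the sides of a triangle agree outside a set of bounded size. Their construction handles any given finite set of triangles. They asked whether, in a torsion-free hyperbolic group, one choice can work for all triangles at once. Such \textbf{globally stable cylinders} were constructed for cubulated hyperbolic groups by Lazarovich and Sageev \cite{LS22}, and for residually finite hyperbolic groups in \cite{PSZ25}. We show that they always exist, with or without torsion. Below, $(y|z)_x$ is the Gromov product.

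\begin{theorem}
\label{thm:Cylinders}
Let $X$ be a Cayley graph of a hyperbolic group $\Gamma$. There are constants $\theta, \tau$ and sets $C(x,y) \subset \Gamma$, for $x,y \in \Gamma$, so that
\begin{enumerate}
 \item $C(x,y) = C(y,x)$ and $C(gx,gy) = gC(x,y)$ for all $g \in \Gamma$;
 \item $C(x,y)$ contains the vertices of every geodesic from $x$ to $y$, and lies in the $\theta$-neighborhood of each such geodesic;
 \item for all $x,y,z \in \Gamma$, the symmetric difference of $C(x,y)$ and $C(x,z)$ has at most $\tau$ points in the ball of radius $(y|z)_x$ about $x$.
\end{enumerate}
\end{theorem}

\subsection{Organization of the paper}
In Section \ref{sec:Background} we fix our conventions on hyperbolic groups and currents, and in Section \ref{sec:Lengths} we relate distances in the group to lengths of currents. We construct the counting functions in Sections \ref{sec:Gates} and \ref{sec:Counting}, and turn them into quasi-trees in Section \ref{sec:Quasi-trees}. Section \ref{sec:Singular} shows that they distinguish singular currents. We then prove Theorem \ref{thm:Main} in Section \ref{sec:Density}, and Theorem \ref{thm:Cylinders} in Section \ref{sec:Cylinders}.

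\section{Background}
\label{sec:Background}
Let $\Gamma$ be a non-elementary hyperbolic group. Let $X$ be its Cayley graph for a finite symmetric generating set, with word metric $d_X$, and let $\oX = \Gamma \cup \partial \Gamma$. The Gromov product of $x,y \in \Gamma$ at $o \in \Gamma$ is
\[
 (x|y)_o = \tfrac 12 \big( d_X(o,x) + d_X(o,y) - d_X(x,y) \big).
\]
Note that $(o|y)_x + (x|y)_o = d_X(x,o)$. For $u,v \in \oX$, we let $(u|v)_o$ be the infimum of $\liminf (u_i|v_i)_o$ over all sequences in $\Gamma$ converging to $u$ and $v$. This function is lower semicontinuous, and it is infinite exactly when $u = v \in \partial \Gamma$. A sequence $u_i$ converges to $u \in \partial\Gamma$ if and only if $(u_i|u)_o \to \infty$. For $x \in \Gamma$, the product $(x|u)_o$ is at most $d_X(o,x)$, and it is 1-Lipschitz in $x$.

We fix an integer $\delta \geq 1$ so that the following standard inequalities hold for all $o,o' \in \Gamma$ and $u,v,w \in \oX$:
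\begin{align}
 (u|w)_o &\geq \min\{(u|v)_o, (v|w)_o\} - \delta, \label{eq:hyp}\\
 (u|v)_{o'} &\geq (u|v)_o - d_X(o,o'), \label{eq:lip}\\
 (u|v)_o &\geq (u|v)_{o'} + d_X(o,o') - (o|u)_{o'} - (o|v)_{o'} - \delta, \label{eq:base}\\
 (o'|u)_o &\geq d_X(o,o') - (o|u)_{o'} - \delta. \label{eq:swap}
\end{align}
For points of $\Gamma$, the last two are identities without the term $\delta$. We also require that the distance from $o$ to any geodesic joining $u$ and $v$ differs from $(u|v)_o$ by at most $\delta$.

We say that a symmetric, $\Gamma$-invariant function $\psi: \Gamma \times \Gamma \to \R$ is \textbf{coarsely additive} if for every $r$ there is a $C$ so that
\[
 |\psi(x,y) + \psi(y,z) - \psi(x,z)| \leq C \quad \text{whenever } (x|z)_y \leq r.
\]
These functions form a vector space. Moving one argument of $\psi$ a bounded distance changes its value by a bounded amount. Every $d \in \D(\Gamma)$ is coarsely additive, because its Gromov products are bounded above by an affine function of those of $d_X$ \cite[Section 2]{OR23}. If $g$ has infinite order, then $(g^{-m}|g^n)_1$ is bounded for $m,n \geq 0$, and so the limit
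\[
 \ell_\psi(g) = \lim_{n \to \infty} \frac{\psi(1,g^n)}{n}
\]
exists.

Let $\partial^2 \Gamma$ be the space of ordered pairs of distinct points of $\partial \Gamma$. A \textbf{geodesic current} is a Radon measure on $\partial^2\Gamma$ that is invariant under $\Gamma$ and under the flip. We write $\C(\Gamma)$ for the cone of currents with the weak$^*$ topology, and $\PC(\Gamma)$ for its projectivization. An element $g$ of infinite order, with repelling and attracting fixed points $g^-$ and $g^+$, defines a current $\mu_g$. It is the sum, over all cosets $h\langle g \rangle$, of the Dirac masses at $(hg^-,hg^+)$ and at $(hg^+,hg^-)$. Bonahon showed that $\PC(\Gamma)$ is compact, and that the multiples of the currents $\mu_g$ are dense in $\C(\Gamma)$ \cite{Bon91}.

We will use the geodesic flow of $\Gamma$, in the form given by Mineyev \cite{Min05}. There is a proper metric on $\F = \partial^2\Gamma \times \R$, and a proper cocompact isometric action of $\Gamma$ on $\F$, which covers the action on $\partial^2 \Gamma$ and commutes with the flow $\phi^t(\xi,\eta,s) = (\xi,\eta,s+t)$. Orbit maps $\Gamma \to \F$ are quasi-isometries, and the flow line over $(\xi,\eta)$ is a quasi-geodesic from $\xi$ to $\eta$, with uniform constants.

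\subsection{Notation}
We write $B(x,r)$ for the set of vertices at distance at most $r$ from $x$ in $X$, and $\beta(r)$ for its cardinality. A term $O(1)$ is bounded independently of the points, times and exponents that appear in the formula.

\section{Lengths of currents}
\label{sec:Lengths}
The two lemmas of this section let us pass between distances in $\Gamma$ and functions on $\C(\Gamma)$. Versions of them for metrics appear in \cite{EPS20,OR23,COR25}. We include proofs, since we need them for all coarsely additive functions and in the presence of torsion.

\begin{lem}
\label{lem:Extension}
If $\psi$ is coarsely additive, then there is a unique continuous linear function $\ell_\psi : \C(\Gamma) \to \R$ with $\ell_\psi(\mu_g) = \ell_\psi(g)$ for all $g$ of infinite order. If $\psi \in \D(\Gamma)$, then $\ell_\psi(\nu) > 0$ for all $\nu \neq 0$.
\end{lem}
\begin{proof}
Uniqueness follows from Bonahon's density theorem. Choose a continuous, compactly supported function $\chi \geq 0$ on $\F$ with $\sum_{w \in \Gamma} \chi(w^{-1}u) = 1$ for all $u$. For a continuous $\Gamma$-invariant function $F$ on $\F$, set
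\[
 \langle F, \nu \rangle = \int \chi F \, d\nu \, ds.
\]
This is continuous and linear in $\nu$. It does not depend on $\chi$, and so $\langle F \circ \phi^t, \nu \rangle = \langle F, \nu \rangle$. For $t \geq 0$, define the $\Gamma$-invariant function
\[
 \Psi_t(u) = \sum_{w,w' \in \Gamma} \chi(w^{-1}u)\, \chi(w'^{-1}\phi^t u)\, \psi(w,w').
\]
The elements $w$ with $\chi(w^{-1}u) > 0$ form a set of bounded diameter, which traces out a uniform quasi-geodesic as $u$ moves along a flow line. By the Morse lemma and coarse additivity, there is a $C$ with $|\Psi_{s+t} - \Psi_s - \Psi_t \circ \phi^s| \leq C$ for all $s,t \geq 0$. Thus $\langle \Psi_t, \nu \rangle$ is additive in $t$ up to an error $C \langle 1,\nu \rangle$. So $\langle \Psi_t, \nu \rangle / t$ converges as $t \to \infty$, and it differs from its limit by at most $C \langle 1, \nu \rangle / t$. The limit is therefore continuous and linear in $\nu$. We let $\ell_\psi(\nu)$ be half of it.

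Suppose $g$ translates the flow line over $(g^-,g^+)$ by $t_g > 0$. On this line, we have $\Psi_{nt_g} = \psi(1,g^n) + O(1)$ on any fundamental interval. The part of $\mu_g$ on the orbit of $(g^-,g^+)$ contributes the integral of $\Psi_{nt_g}$ over such an interval, which is $t_g\psi(1,g^n) + O(1)$. So it contributes $\ell_\psi(g)$ to the limit. The other part contributes $\ell_\psi(g^{-1}) = \ell_\psi(g)$. Hence $\ell_\psi(\mu_g) = \ell_\psi(g)$.

Lastly, if $\psi \in \D(\Gamma)$, then $\Psi_t \geq ct - O(1)$ for some $c > 0$. So $2\ell_\psi(\nu) \geq c \langle 1, \nu \rangle$, which is positive for $\nu \neq 0$.
\end{proof}

The next proof is the usual closing argument, as in \cite{DGLM11}.

\begin{lem}
\label{lem:Bounded_below}
If $\psi$ is coarsely additive, and $\ell_\psi(h) \geq 0$ for all $h$ of infinite order, then $\psi$ is bounded below.
\end{lem}
\begin{proof}
Take high powers $f_1,f_2,f_3$ of three infinite order elements with disjoint fixed sets. We can arrange that, for some $r$, we have $(f_i|f_j)_1 \leq r$ and $(f_i^{-1}|f_j^{-1})_1 \leq r$ for $i \neq j$, while $d_X(1,f_i) > 2r + 4\delta$. It is enough to bound $\psi(1,g)$ from below when $d_X(1,g) > 2r+4\delta$.

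By (\ref{eq:hyp}), at most one $i$ has $(g^{-1}|f_i)_1 > r + \delta$, and at most one has $(g|f_i^{-1})_1 > r+\delta$. Let $f$ be one of the $f_i$ for which neither happens. Let $x_0, x_1, x_2, \dots$ be the sequence $1, g, gf, gfg, \dots$. Then $(x_{j-1}|x_{j+1})_{x_j} \leq r + \delta$ for all $j \geq 1$. We claim that
\[
 (x_0|x_{j+1})_{x_j} \leq r+2\delta.
\]
This holds for $j=1$. If it holds for $j-1$, then $(x_0|x_{j-1})_{x_j} > r + 2\delta$, since $d_X(x_{j-1},x_j) > 2r+4\delta$. So it holds for $j$ by (\ref{eq:hyp}).

It follows that $d_X(x_0,x_j)$ is strictly increasing, so $h = gf$ has infinite order. By coarse additivity, $\psi(1,h^n) \leq n(\psi(1,g) + \psi(1,f) + 2C)$, where $C$ does not depend on $g$. As $\ell_\psi(h) \geq 0$, we get $\psi(1,g) \geq -\max_i \psi(1,f_i) - 2C$.
\end{proof}

\section{Constructing gates}
\label{sec:Gates}
Let $\Lambda$ be the set of pairs $(\xi,\eta) \in \partial^2\Gamma$ with $(\xi|\eta)_1 \leq \delta$. Its translates cover $\partial^2 \Gamma$. We say that an integer $K \geq 50\delta$ is \textbf{admissible} for $(\xi,\eta) \in \Lambda$ if
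\begin{equation}
\label{eq:admissible}
 (u|wv)_1 < K - 46\delta \quad \text{whenever } u,v \in \{\xi,\eta\},\ w \in B(1,72\delta) \text{ and } u \neq wv.
\end{equation}
This is a finite list of conditions on finite numbers, so every large enough $K$ is admissible. We fix $(\xi,\eta) \in \Lambda$ and an admissible $K$ until the end of Section \ref{sec:Quasi-trees}.

A \textbf{gate} is a triple $A = (o_A, \xi_A, \eta_A)$ of the form $(w, w\xi, w\eta)$ or $(w, w\eta, w\xi)$, with $w \in \Gamma$. We call $o_A$ its base and $\eta_A$ its tip. Its reverse is the gate $\bar A = (o_A, \eta_A, \xi_A)$. The group $\Gamma$ acts freely on gates, and each vertex is the base of exactly two of them. Define the shadows
\[
 V_A(s) = \{ u \in \oX \ | \ (u|\eta_A)_{o_A} \geq s\}, \qquad U_A = V_A(K-\delta).
\]
Set $L = 25\delta$. We say that a gate $B$ is \textbf{beyond} $A$ if
\[
 d_X(o_A,o_B) \geq L \quad \text{and} \quad (o_A|\eta_B)_{o_B} \leq 8\delta.
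\]
In other words, $B$ is not too close to $A$, and it points away from $o_A$.

\begin{lem}
\label{lem:Nice}
There are sets $Q_A \subset \oX$, one for each gate, so that
\begin{enumerate}
 \item $Q_{gA} = gQ_A$ for all $g \in \Gamma$;
 \item $V_A(K+\delta) \subset Q_A \subset V_A(K)$;
 \item if $B$ is beyond $A$, then $U_B$ is either contained in $Q_A$ or disjoint from it.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $A$, and write $o = o_A$. A \emph{chain} is a finite sequence $B_1, \dots, B_m$ of gates beyond $A$ with $U_{B_i} \cap U_{B_{i+1}} \neq \emptyset$ for each $i$. Its \emph{support} is the union of the sets $U_{B_i}$. Let $Q_A$ be the union of $V_A(K+\delta)$ and the supports of all chains for which $U_{B_1}$ meets $V_A(K+\delta)$.

Property (1) is clear. If $B$ is beyond $A$ and $U_B$ meets $Q_A$, then either $B$ alone is such a chain, or we can append $B$ to an initial part of such a chain. This gives (3). What remains is to show that $Q_A \subset V_A(K)$, and for this we need the supports of chains to be small.

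For $B$ beyond $A$, let $D_B = d_X(o,o_B)$ and $t_B = K + D_B - 19\delta$. If $u \in U_B$, then $(u|\eta_B)_{o_B} > 9\delta$, so (\ref{eq:hyp}) gives $(o|u)_{o_B} \leq 9\delta$. Thus, by (\ref{eq:base}) and (\ref{eq:swap}),
\begin{equation}
\label{eq:depth}
 (u|\eta_B)_o \geq t_B \ \text{ for all } u \in U_B, \qquad (o_B|\eta_B)_o \geq D_B - 9\delta.
\end{equation}

We claim that if $B$ is a member of a chain with $D_B$ minimal, then
\begin{equation}
\label{eq:chain}
 (u|\eta_B)_o \geq t_B - \delta \quad \text{for all $u$ in the support of the chain.}
\end{equation}
We argue by induction on the length of the chain. Call an index $i$ \emph{large} if $D_{B_i} \leq D_B + L$, and \emph{small} otherwise. There is at least one large index, so each maximal run of consecutive small indices is a shorter chain. By induction and (\ref{eq:hyp}), any two points $u,v$ in the support of such a run satisfy
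\begin{equation}
\label{eq:run}
 (u|v)_o \geq t_B + L - 2\delta \geq t_B.
\end{equation}

Suppose $i<j$ are large, and no large index lies between them. Then $U_{B_i}$ and $U_{B_j}$ either meet each other, or both meet the support of a run. In either case, (\ref{eq:depth}) and (\ref{eq:run}) give
\[
 (\eta_{B_i}|\eta_{B_j})_o \geq t_B - 2\delta.
\]
Since $t_B - 2\delta \geq D_B - 9\delta$, the second part of (\ref{eq:depth}) now gives $(o_{B_i}|o_{B_j})_o \geq D_B - 11\delta$. Therefore,
\[
 d_X(o_{B_i}, o_{B_j}) \leq 2(D_B + L) - 2(D_B - 11\delta) = 72\delta.
\]
On the other hand, by (\ref{eq:lip}),
\[
 (\eta_{B_i}|\eta_{B_j})_{o_{B_i}} \geq t_B - 2\delta - (D_B + L) = K - 46\delta.
\]
Translating by $o_{B_i}^{-1}$ and using (\ref{eq:admissible}), we see that $\eta_{B_i} = \eta_{B_j}$.

So all gates with large index have the same tip, $\eta_B$. If $i$ is large and $v \in U_{B_i}$, then $(v|\eta_B)_o \geq t_B$ by (\ref{eq:depth}). The support of each run contains such a point $v$. By (\ref{eq:run}) and (\ref{eq:hyp}), every point $u$ in that support has $(u|\eta_B)_o \geq t_B - \delta$. This proves (\ref{eq:chain}).

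Finally, suppose the support of a chain contains $u$, and also a point $v \in V_A(K+\delta)$. By (\ref{eq:chain}), we have $(u|v)_o \geq t_B - 2\delta \geq K + 4\delta$. So $(u|\eta_A)_o \geq K$, as required.
\end{proof}

\begin{rem}
We do not assume that $\xi$ and $\eta$ have trivial stabilizers. Torsion, or a short translation along the geodesic from $\xi$ to $\eta$, produces nearby gates with the same tip. Their shadows are concentric, so they cannot be strung into a chain of large diameter.
\end{rem}

\section{Counting gates}
\label{sec:Counting}
We say that a pair $(x,y) \in \Gamma \times \Gamma$ \textbf{passes} the gate $A$ if $x \in Q_{\bar A}$ and $y \in Q_A$. Let $\A(x,y)$ be the set of gates passed by $(x,y)$, and let
\[
 N(x,y) = |\A(x,y)|.
\]
We call $N$ the \textbf{counting function} of $(\xi,\eta,K)$. It is $\Gamma$-invariant. It is also symmetric, because reversal takes $\A(x,y)$ to $\A(y,x)$. The next lemma shows that it is finite, and that the gates in $\A(x,y)$ are lined up along a geodesic.

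\begin{lem}
\label{lem:Position}
Let $A,B \in \A(x,y)$, and set $a = d_X(x,o_A)$ and $b = d_X(x,o_B)$. Then
\begin{enumerate}
 \item $(x|y)_{o_A} \leq 3\delta$ and $K \leq a \leq d_X(x,y) + 6\delta - K$;
 \item $d_X(o_A,o_B) \leq |b-a| + 8\delta$;
 \item if $b \geq a + L$, then $B$ is beyond $A$.
\end{enumerate}
In particular, given an interval of length $s$, at most $2\beta(s+8\delta)$ gates $A \in \A(x,y)$ have $d_X(x,o_A)$ in that interval.
\end{lem}
\begin{proof}
At the base point $o_A$, we have $(x|\xi_A) \geq K$, $(y|\eta_A) \geq K$ and $(\xi_A|\eta_A) \leq \delta$. Two applications of (\ref{eq:hyp}) give $(x|y)_{o_A} \leq 3\delta$. Both $x$ and $y$ are at distance at least $K$ from $o_A$, and (1) follows.

Assume $a \leq b$. By (1), both $(o_A|y)_x$ and $(o_B|y)_x$ are at least $a - 3\delta$. So $(o_A|o_B)_x \geq a - 4\delta$, which is (2).

If $b \geq a+L$, then $d_X(o_A,o_B) \geq L$. Moreover,
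\begin{align*}
 2(o_A|y)_{o_B} &= d_X(o_A,o_B) + d_X(o_B,y) - d_X(o_A,y) \\
 &\leq (b-a+8\delta) + (d_X(x,y) - b + 6\delta) - (d_X(x,y) - a) = 14\delta.
\end{align*}
Since $(y|\eta_B)_{o_B} \geq K$, we get $(o_A|\eta_B)_{o_B} \leq 8\delta$ from (\ref{eq:hyp}).
\end{proof}

We now show that two geodesics pass essentially the same gates for as long as they travel together.

\begin{lem}
\label{lem:Stable}
There is a constant $M$ so that, for all $x,y,z \in \Gamma$, at most $M$ gates $A \in \A(x,y) \setminus \A(x,z)$ satisfy $d_X(x,o_A) \leq (y|z)_x$.
\end{lem}
\begin{proof}
Let $p = (y|z)_x$. At most $2\beta(K+8\delta)$ gates in $\A(x,y)$ have $p - K < d_X(x,o_A) \leq p$. So we only need to consider those with $d_X(x,o_A) \leq p-K$. If there are any, let $B$ be one whose base is farthest from $x$. By (\ref{eq:lip}), $(y|z)_{o_B} \geq K$. Since $y \in V_B(K)$, both $y$ and $z$ lie in $U_B$.

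Suppose $A \in \A(x,y)$ has $d_X(x,o_A) \leq d_X(x,o_B) - L$. Then $B$ is beyond $A$, and $U_B$ meets $Q_A$ at $y$. By Lemma \ref{lem:Nice}(3), we get $z \in Q_A$, and so $A \in \A(x,z)$. Thus, we can take $M = 2\beta(K+8\delta) + 2\beta(L+8\delta)$.
\end{proof}

\begin{lem}
\label{lem:Additive}
The function $N$ is coarsely additive. Moreover, there is a constant $C_0$ so that
\begin{align}
 N(x,z) &\leq N(x,y) + N(y,z) + C_0 &&\text{for all } x,y,z, \label{eq:triangle}\\
 N(x,z) &\geq N(x,y) + N(y,z) - C_0 &&\text{if $y$ is on a geodesic from $x$ to $z$.} \label{eq:reverse}
\end{align}
\end{lem}
\begin{proof}
Let $n(x;y,z)$ be the number of $A \in \A(x,y)$ with $d_X(x,o_A) \leq (y|z)_x$. By Lemma \ref{lem:Stable},
\[
 n(x;y,z) = n(x;z,y) + O(1).
\]
Next, $(y|z)_x + (x|z)_y = d_X(x,y)$, while each $A \in \A(x,y)$ satisfies
\[
 d_X(x,y) \leq d_X(x,o_A) + d_X(o_A,y) \leq d_X(x,y) + 6\delta.
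\]
So unless $d_X(x,o_A) - (y|z)_x$ lies in $[0,6\delta]$, exactly one of two things happens: $A$ is counted by $n(x;y,z)$, or $\bar A$ is counted by $n(y;x,z)$. By Lemma \ref{lem:Position},
\[
 N(x,y) = n(x;y,z) + n(y;x,z) + O(1).
\]
Applying this to the three sides of a triangle, we get
\[
 N(x,y) + N(y,z) - N(x,z) = 2n(y;x,z) + O(1).
\]
All the claims now follow from the bounds $0 \leq n(y;x,z) \leq 2\beta((x|z)_y)$.
\end{proof}

\section{Quasi-trees}
\label{sec:Quasi-trees}
We will use Manning's bottleneck criterion \cite[Theorem 4.6]{Man05}. It says that a geodesic space is quasi-isometric to a tree if there is a constant $E$ so that any two points have a midpoint that is within $E$ of every path joining them. For a graph, it is enough to consider pairs of vertices, provided the conclusion holds at every point of every geodesic between them. First, we show that $N$ has bottlenecks.

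\begin{lem}
\label{lem:Bottleneck}
There is a constant $C_1$ with the following property. If $m$ is a vertex on a geodesic from $x$ to $y$ in $X$, then every edge path in $X$ from $x$ to $y$ contains a vertex $z$ with $N(m,z) \leq C_1$.
\end{lem}
\begin{proof}
If $N(m,y) = 0$, take $z = y$. Otherwise, choose $A \in \A(m,y)$ with base $o = o_A$ as close to $m$ as possible. By Lemma \ref{lem:Position}(1), every $B \in \A(m,o)$ has
\[
 d_X(m,o_B) < d_X(m,o) - 3\delta \leq (o|y)_m.
\]
By the choice of $A$, no such $B$ lies in $\A(m,y)$. So $N(m,o) \leq M$ by Lemma \ref{lem:Stable}.

Since $m$ is on a geodesic from $x$ to $y$, we have $(x|y)_o \leq (m|y)_o \leq 3\delta$. Any two points of $Q_A$ have Gromov product at least $K-\delta$ at $o$. As $y \in Q_A$, it follows that $x \notin Q_A$. So our path has adjacent vertices $z' \notin Q_A$ and $z \in Q_A$.

Suppose some $B \in \A(o,z)$ has $d_X(o,o_B) \geq L$. We have $(o|z)_{o_B} \leq 3\delta$ and $(z|\eta_B)_{o_B} \geq K$, so $(o|\eta_B)_{o_B} \leq 4\delta$. Thus $B$ is beyond $A$. But $U_B$ contains both $z$ and $z'$, which contradicts Lemma \ref{lem:Nice}(3). Therefore $N(o,z) \leq 2\beta(L)$, and by (\ref{eq:triangle}) we can take $C_1 = M + 2\beta(L) + C_0$.
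\end{proof}

For $n > 2C_0$, let $T$ be the graph with vertex set $\Gamma$, in which distinct vertices $x,y$ are joined by an edge of length 1 when $N(x,y) \leq n$. The group acts on $T$ by graph automorphisms. By Lemma \ref{lem:Position}(1), $N$ vanishes on equal or adjacent vertices of $X$. So every edge path in $X$ is an edge path in $T$, and $T$ is connected.

\begin{lem}
\label{lem:Quasi-tree}
The graph $T$ is a quasi-tree, and $d_T$ is coarsely additive on $\Gamma$. For all $x,y \in \Gamma$,
\begin{equation}
\label{eq:compare}
 (n-2C_0)\big(d_T(x,y) - 1\big) \leq N(x,y) \leq (n+C_0)\, d_T(x,y).
\end{equation}
\end{lem}
\begin{proof}
The upper bound follows from (\ref{eq:triangle}). For the lower bound, take a geodesic from $x$ to $y$ in $X$. Let $x_0 = x$, and let $x_{i+1}$ be the last vertex on this geodesic with $N(x_i,x_{i+1}) \leq n$. We reach $y$ after $k \geq d_T(x,y)$ steps. By (\ref{eq:triangle}), every step but the last has $N(x_i,x_{i+1}) > n - C_0$. So $N(x,y) \geq (k-1)(n-2C_0)$ by (\ref{eq:reverse}).

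Now take any edge path in $T$ from $x$ to $y$, and replace each of its edges by a geodesic in $X$. By (\ref{eq:reverse}) and (\ref{eq:compare}), the new vertices are a bounded $T$-distance from the old ones. Applying Lemma \ref{lem:Bottleneck} to the new path, we get a constant $E$ for which the following holds. If $m$ is a vertex on a geodesic from $x$ to $y$ in $X$, then every path in $T$ from $x$ to $y$ comes within $T$-distance $E$ of $m$. In particular, $d_T(x,m) + d_T(m,y) \leq d_T(x,y) + 2E$. Since $d_T \leq d_X$, this implies that $d_T$ is coarsely additive.

Lastly, let $p$ be a point on a geodesic $\gamma$ from $x$ to $y$ in $T$. Any geodesic from $x$ to $y$ in $X$ has a vertex $m$ with $|d_T(x,m) - d_T(x,p)| \leq 1$. Some point $q$ of $\gamma$ is within $E$ of $m$. Then $d_T(p,q) = |d_T(x,p) - d_T(x,q)| \leq E+1$, and so $d_T(p,m) \leq 2E+1$. Thus every path from $x$ to $y$ comes within $3E+1$ of $p$, and Manning's criterion applies.
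\end{proof}

\section{Distinguishing singular currents}
\label{sec:Singular}
By Lemmas \ref{lem:Extension} and \ref{lem:Additive}, each counting function $N$ has a continuous length function $\ell_N$ on $\C(\Gamma)$. We can estimate it by the measure of a small box. For $(\xi,\eta) \in \Lambda$, let
\[
 R_{\xi,\eta}(s) = \{ (u,v) \in \partial\Gamma \times \partial \Gamma \ | \ (u|\xi)_1 \geq s,\ (v|\eta)_1 \geq s \}.
\]
By (\ref{eq:hyp}), the closure of $R_{\xi,\eta}(s)$ lies in $R_{\xi,\eta}(s-\delta)$, and its interior contains $R_{\xi,\eta}(s+\delta)$. If $s > 4\delta$, then the closure misses the diagonal, so it is a compact subset of $\partial^2\Gamma$.

\begin{lem}
\label{lem:Box}
Let $N$ be the counting function of $(\xi,\eta,K)$, and write $R = R_{\xi,\eta}$. Then for every current $\nu$,
\[
 \nu\big(R(K+3\delta)\big) \leq \ell_N(\nu) \leq \nu\big(R(K-2\delta)\big).
\]
\end{lem}
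\begin{proof}
It is enough to show that
\begin{equation}
\label{eq:rational}
 \mu_g\big(R(K+2\delta)\big) \leq \ell_N(g) \leq \mu_g\big(R(K-\delta)\big)
\end{equation}
for all $g$ of infinite order. Indeed, $\nu$ is a limit of multiples of such currents $\mu_g$, and $\ell_N$ is continuous. So $\ell_N(\nu)$ lies between the $\nu$-measure of the interior of $R(K+2\delta)$ and that of the closure of $R(K-\delta)$.

Let $Z(s)$ be the set of gates $A$ with $g^- \in V_{\bar A}(s)$ and $g^+ \in V_A(s)$. The gate $(w,w\xi,w\eta)$ is in $Z(s)$ exactly when $w^{-1}(g^-,g^+) \in R(s)$, and its reverse is in $Z(s)$ exactly when $w^{-1}(g^+,g^-) \in R(s)$. Thus $Z(s)$ is a union of $\mu_g(R(s))$ orbits of $\langle g \rangle$.

Choose one gate from each orbit in $Z(K+2\delta)$. Since $g^{\pm j} \to g^\pm$, Lemma \ref{lem:Nice}(2) gives a $j_0$ so that $(g^{-j},g^{j'})$ passes all of the chosen gates whenever $j,j' \geq j_0$. So $(1,g^n)$ passes their translates by $g^j$ for all $j_0 \leq j \leq n-j_0$. This gives the lower bound in (\ref{eq:rational}).

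Conversely, suppose $(1,g^n)$ passes $A$. By the Morse lemma, $o_A \in B(g^j,r)$ for some $0 \leq j \leq n$, where $r$ does not depend on $n$. Then $g^{-j}A$ is one of the finitely many gates based in $B(1,r)$, and it is passed by $(g^{-j},g^{n-j})$. If $j$ and $n-j$ are both large enough, this forces $g^{-j}A \in Z(K-\delta)$. So all but $O(1)$ of the gates passed by $(1,g^n)$ lie in $Z(K-\delta)$. Each orbit in $Z(K-\delta)$ has at most $n + O(1)$ gates based within $r$ of $\{1,g,\dots,g^n\}$, which gives the upper bound.
\end{proof}

\begin{lem}
\label{lem:Singular}
Let $\nu_1,\nu_2$ be mutually singular currents, with $\nu_2 \neq 0$. Then there is a counting function $N$ with $\ell_N(\nu_1) < \ell_N(\nu_2)$.
\end{lem}
\begin{proof}
We have $\nu_2(\Lambda) > 0$. The pairs for which a given $K$ is admissible form a Borel subset of $\Lambda$, and these subsets increase to $\Lambda$. So we can find $K_0$ and a compact set $F \subset \Lambda$ with $\nu_2(F) > 0$ and $\nu_1(F) = 0$, so that every $K \geq K_0$ is admissible for every point of $F$.

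Fix $K \geq K_0$. Choose a maximal family of points $(\xi_j,\eta_j) \in F$ so that, writing $R_j = R_{\xi_j,\eta_j}$, we have $(\xi_k,\eta_k) \notin R_j(K+3\delta)$ for $j \neq k$. This condition is symmetric in $j$ and $k$, so the sets $R_j(K+3\delta)$ cover $F$.

We claim that the family is finite, and that the sets $R_j(K-2\delta)$ have multiplicity at most $\beta(22\delta)^2$. Let $a_j$ and $b_j$ be the vertices at distance $K+6\delta$ from $1$ on geodesic rays from $1$ to $\xi_j$ and $\eta_j$. By (\ref{eq:swap}), $(a_j|\xi_j)_1$ and $(b_j|\eta_j)_1$ are at least $K+4\delta$. If $(a_j,b_j) = (a_k,b_k)$, then $(\xi_k,\eta_k) \in R_j(K+3\delta)$, and so $j=k$. Hence the family is finite. If $R_j(K-2\delta)$ meets $R_k(K-2\delta)$, then $(\xi_j|\xi_k)_1 \geq K-3\delta$. So $(a_j|a_k)_1 \geq K-5\delta$, that is, $d_X(a_j,a_k) \leq 22\delta$. Likewise, $d_X(b_j,b_k) \leq 22\delta$. This proves the claim.

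Let $N_j$ be the counting function of $(\xi_j,\eta_j,K)$. By Lemma \ref{lem:Box},
\[
 \sum_j \ell_{N_j}(\nu_2) \geq \nu_2(F), \qquad \sum_j \ell_{N_j}(\nu_1) \leq \beta(22\delta)^2\, \nu_1\Big(\bigcup_j R_j(K-2\delta)\Big).
\]
Any given neighborhood of $F$ contains this union once $K$ is large. Since $\nu_1(F) = 0$, the second sum tends to 0 as $K \to \infty$. So for large $K$, some $j$ has $\ell_{N_j}(\nu_1) < \ell_{N_j}(\nu_2)$.
\end{proof}

\section{Density of products of quasi-trees}
\label{sec:Density}
We can now approximate any metric in $\D(\Gamma)$ by counting functions. Following \cite{Sapir22}, we compare the two through the ratio of their lengths on all of $\PC(\Gamma)$.

\begin{lem}
\label{lem:Approximation}
Let $d \in \D(\Gamma)$ and $0 < \epsilon < 1$. Then there are counting functions $N_1,\dots,N_k$, numbers $c_1, \dots, c_k > 0$, and a constant $C$ so that
\[
 (1-\epsilon)\, d - C \leq \sum_{i=1}^k c_i N_i \leq (1+\epsilon)\, d + C.
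\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:Extension}, the set $P = \{\nu \in \C(\Gamma) \ | \ \ell_d(\nu) = 1\}$ is a copy of $\PC(\Gamma)$. So it is compact and convex. On $P$, the function $\ell_N$ is exactly the ratio $\ell_N/\ell_d$. We claim that the constant function 1 is a uniform limit on $P$ of positive linear combinations of the functions $\ell_N$.

Suppose not. By the Hahn--Banach and Riesz theorems, there are finite positive measures $m_1,m_2$ on $P$ with
\[
 m_1(P) < m_2(P), \qquad \int \ell_N \, dm_1 \geq \int \ell_N \, dm_2 \ \text{ for every counting function } N.
\]
Let $\nu_i = \int_P \nu \, dm_i(\nu)$. This is a current, and $\ell(\nu_i) = \int \ell \, dm_i$ for each continuous linear function $\ell$ on $\C(\Gamma)$. Thus,
\[
 \ell_d(\nu_1) < \ell_d(\nu_2), \qquad \ell_N(\nu_1) \geq \ell_N(\nu_2) \ \text{ for every } N.
\]
The largest measure lying below both $\nu_1$ and $\nu_2$ is invariant under $\Gamma$ and the flip, so it is a current. Subtracting it from $\nu_1$ and $\nu_2$ preserves these inequalities, and makes the two currents mutually singular. The first inequality shows that we still have $\nu_2 \neq 0$. But then the second contradicts Lemma \ref{lem:Singular}. This proves the claim.

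So there is a sum $\psi = \sum c_i N_i$, with $c_i > 0$, for which $(1-\epsilon)\ell_d \leq \ell_\psi \leq (1+\epsilon)\ell_d$ on all currents. To finish, apply Lemma \ref{lem:Bounded_below} to $\psi - (1-\epsilon)d$ and to $(1+\epsilon)d - \psi$.
\end{proof}

We recall the statement of our main result.

\begin{MainThm}
For each $d \in \D(\Gamma)$ and $\epsilon > 0$, there is an isometric action of $\Gamma$ on a finite product of quasi-trees whose $\ell^1$ orbit pseudometric $d'$ satisfies $(1-\epsilon)d - C \leq d' \leq (1+\epsilon)d + C$ for some $C$.
\end{MainThm}
\begin{proof}
We may assume $\epsilon < 1$. Apply Lemma \ref{lem:Approximation} with $\epsilon/2$, and let $C_0$ satisfy Lemma \ref{lem:Additive} for each of $N_1, \dots, N_k$. For $n > 2C_0$, let $T_i$ be the quasi-tree that Lemma \ref{lem:Quasi-tree} associates to $N_i$ and $n$. Rescale it so that its edges have length $c_i n$, and let $p_i$ be the vertex $1$. By (\ref{eq:compare}), the sum $d' = \sum_i d_{T_i}$ satisfies
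\[
 \frac{n}{n+C_0} \sum_i c_i N_i \ \leq \ d' \ \leq \ \frac{n}{n-2C_0} \sum_i c_i N_i + n \sum_i c_i.
\]
Taking $n$ large enough gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Dense}]
The pseudometric $d'$ above is left-invariant and quasi-isometric to $d_X$. It is coarsely additive by Lemma \ref{lem:Quasi-tree}, so geodesics of $X$ are uniform rough geodesics for $d'$ after reparametrization. Hyperbolicity is a quasi-isometry invariant of roughly geodesic spaces \cite{BS00}, so $d' \in \D(\Gamma)$. The inequalities $(1-\epsilon)\ell_d \leq \ell_{d'} \leq (1+\epsilon)\ell_d$ hold on the currents $\mu_g$, and therefore on all currents. Thus $d_{Th}(d,d') \leq \log \frac{1+\epsilon}{1-\epsilon}$.
\end{proof}

\section{Globally stable cylinders}
\label{sec:Cylinders}
By Lemma \ref{lem:Approximation}, finitely many systems of gates suffice for every long geodesic to pass gates at a definite rate. By Lemma \ref{lem:Stable}, the set of gates passed is stable. So we can use these gates as the core of a cylinder.

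\begin{CylThm}
Every hyperbolic group has globally stable cylinders in each of its Cayley graphs.
\end{CylThm}
\begin{proof}
If $\Gamma$ is finite, take $C(x,y) = \Gamma$. If $\Gamma$ is two-ended, it acts properly and cocompactly by isometries on $\R$, with some orbit map $f$. We then take $C(x,y)$ to be the preimage under $f$ of a large fixed neighborhood of the interval between $f(x)$ and $f(y)$. So assume that $\Gamma$ is non-elementary.

Apply Lemma \ref{lem:Approximation} to $d = d_X$ and $\epsilon = 1/2$. We now write $\A(x,y)$ for the disjoint union, over the $k$ resulting systems, of the sets of gates passed by $(x,y)$. Then there are $a,b > 0$ with
\[
 |\A(x,y)| \geq a\, d_X(x,y) - b
\]
for all $x,y$. Lemma \ref{lem:Stable} holds for this union, with $M$ the sum of the $k$ constants. Choose an integer $s$ with $2as - b > 2M$, set $r = 3s$, and define
\[
 C(x,y) = B(x,r) \cup B(y,r) \cup \bigcup_{A \in \A(x,y)} B(o_A,r).
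\]
These sets are equivariant, and they are symmetric in $x$ and $y$ because reversing a gate does not change its base. This is property (1).

By Lemma \ref{lem:Position}(1), each base $o_A$ above is within $4\delta$ of every geodesic from $x$ to $y$. So $C(x,y)$ lies in the $\theta$-neighborhood of each such geodesic, for $\theta = r+4\delta$. Conversely, let $m$ be a vertex on one of them. If $m$ is within $s$ of $x$ or $y$, then $m \in C(x,y)$. Otherwise, let $p$ and $q$ be the vertices of the geodesic at distance $s$ before and after $m$. Every $A \in \A(p,q)$ has
\[
 d_X(p,o_A) \leq d_X(p,q) = (q|y)_p.
\]
So by Lemma \ref{lem:Stable}, all but $M$ gates of $\A(p,q)$ lie in $\A(p,y)$. By the same argument with $y$ as the starting point, all but $M$ gates of $\A(p,y)$ lie in $\A(x,y)$. Since $|\A(p,q)| > 2M$, some gate $A$ lies in both $\A(p,q)$ and $\A(x,y)$. Then $d_X(m,o_A) \leq 3s$, and so $m \in C(x,y)$. This is property (2).

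Lastly, suppose $v \in C(x,y) \setminus C(x,z)$ and $d_X(x,v) \leq (y|z)_x$. Then either $v \in B(y,r)$, or $v \in B(o_A,r)$ for some $A \in \A(x,y) \setminus \A(x,z)$ with $d_X(x,o_A) \leq (y|z)_x + r$. By Lemmas \ref{lem:Position} and \ref{lem:Stable}, there are at most $M + 2k\beta(r+8\delta)$ such gates. The same bound holds with $y$ and $z$ exchanged. So property (3) holds with
\[
 \tau = 2\beta(r)\big(1 + M + 2k\beta(r+8\delta)\big). \qedhere
\]
\end{proof}

\end{document}
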